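\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Branching processes with annihilation: survival regime and critical extinction.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study branching processes on $\Z^d$, $d\ge1$, in which two individuals annihilate when they occupy the same site. The offspring rule is symmetric, has finite range and may or may not preserve parity. This family contains branching annihilating random walks, annihilating branching processes and the moment duals of the Neuhauser--Pacala and rebellious voter models.

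Although these processes are not monotone, we show that the Bezuidenhout--Grimmett theory of the contact process holds for them, with no smallness assumption on any rate. The survival probability is a continuous function of the rates, so the process dies out at every critical point. The process survives if and only if its moment dual does, and then both satisfy a complete convergence theorem. In particular, we answer two questions of Sturm and Swart.
\end{abstract}

\textbf{Keywords}: Branching annihilating random walk, moment duality, continuous phase transition, complete convergence, coexistence.

\textbf{MSC}: Primary 60K35; Secondary 60J80.

\section{Introduction and main results.}

For a non-degenerate Bienaym\'e--Galton--Watson process, survival is a robust property: it persists under small changes of the offspring distribution, and a critical process dies out. The corresponding statement is much deeper when individuals live in space and interact. For the contact process it is a theorem of Bezuidenhout and Grimmett \cite{BG}, which Bezuidenhout and Gray \cite{BGr} extended to attractive spin systems. It says that survival can be detected in a finite space-time box, and most of what is known about the supercritical contact process in general dimension rests on it. Its proof uses that additional individuals can only help, and that increasing events are positively correlated.

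Both properties fail when individuals \emph{annihilate}. Gonz\'alez Casanova, Pardo and P\'erez \cite{GPP} described the long term behaviour of non-spatial branching processes with interactions in the subcritical cooperative regime. They singled out annihilation as the interaction which is poorly understood, and treated it by a comparison with competition. In space, such a comparison only gives a sufficient condition for extinction. Our purpose is to describe the spatial process throughout its survival regime.

Let us recall some examples. In the \emph{branching annihilating random walk} of Bramson and Gray \cite{BrG}, individuals on $\Z$ jump to neighbouring sites, place single offspring on neighbouring sites and annihilate in pairs. It survives if the jump rate is small and dies out if it is large. In the \emph{annihilating branching process} of Bramson, Ding and Durrett \cite{BDD}, jumps are replaced by deaths. When offspring are born in pairs and there are no deaths, one obtains the \emph{parity-preserving} systems of Cardy and T\"auber \cite{CT}. These are dual to models of balancing selection, such as that of Neuhauser and Pacala \cite{NP}; see Sturm and Swart \cite{SS}.

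We treat these examples together. Let $E=\{0,1\}^{\Z^d}$, regarded as a vector space over $\mathbb F_2$. Fix a finite family $\mathcal O$ of finite subsets of $\Z^d$, other than $\{0\}$, and strictly positive rates $\pi=(\pi_A,A\in\mathcal O)$. The \emph{branching process with annihilation} $Z=(Z_t,t\ge0)$ takes values in $E$ and evolves as follows:
\begin{itemize}
\item[i)] \emph{reproduction:} at rate $\pi_A$, an individual at $x$ is replaced by one individual at each site of $x+A$ (this is a death if $A=\emptyset$ and a jump if $A$ is a singleton),
\item[ii)] \emph{annihilation:} two individuals at the same site are removed at once.
\end{itemize}
Thus its generator acts on local functions by
\[
Qf(\eta)=\sum_{x\in\Z^d}\sum_{A\in\mathcal O}\pi_A\Big(f\big(\eta+\eta(x)(1_{\{x\}}+1_{x+A})\big)-f(\eta)\Big).
\]
We make the following assumptions, where $e_1$ is the first unit vector.
\begin{itemize}
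\item[(A1)] $\mathcal O$ and $\pi$ are invariant under the group $\mathbb G$ generated by reflections and permutations of the coordinates.
\item[(A2)] $\mathcal O$ contains a set with at least two points. It also contains either $\{e_1\}$, or both $\emptyset$ and $\{0,e_1\}$.
\item[(A3)] If $d=1$, then $\mathcal O\ne\{\{-1\},\{1\},\{-1,0,1\}\}$.
\end{itemize}
The model excluded by (A3) and its dual are known to die out for all rates; see Sudbury \cite{Su} and \cite[Section 2.1]{SS}. We write $\Pi$ for the set of strictly positive $\mathbb G$-invariant rates on $\mathcal O$. The model is \emph{parity-preserving} if every $A\in\mathcal O$ has odd cardinality.

The dual of $Z$ is the spin system $X=(X_t,t\ge0)$ on $E$ in which, at rate $\pi_A$, the value $\xi(x)$ is replaced by $\sum_{y\in A}\xi(x+y)$ modulo 2. Put $\langle\eta,\xi\rangle=\sum_x\eta(x)\xi(x)$ modulo 2. If $\eta$ or $\xi$ is finite, then
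\begin{equation}\label{dual}
\EE_\eta\big[(-1)^{\langle Z_t,\xi\rangle}\big]=\EE_\xi\big[(-1)^{\langle\eta,X_t\rangle}\big];
\end{equation}
see Griffeath \cite{Gr}. This is a moment duality, since $(-1)^{\langle\eta,\xi\rangle}=\prod_xs(x)^{\eta(x)}$ with $s=(-1)^\xi$.

From now on $Y$ stands for either $Z$ or $X$, and $Y'$ for the other one. The \emph{traps} of $Y$ are the empty configuration $0$ and, for $X$ in the parity-preserving case, also the constant configuration $\mathbf 1$. We denote by $\tau$ and $\tau'$ the times at which $Y$ and $Y'$ hit a trap. Let $\V=\V(Y)$ be the space of finite configurations, except for $Z$ in the parity-preserving case, where it is the space of finite configurations of even size. We say that $Y$ \emph{survives} if $\PP_\eta(\tau=\infty)>0$ for some $\eta\in\V$, and that it \emph{dies out} otherwise. By \eqref{dual}, the process $Y$ started from product measure with density $1/2$ converges to a translation invariant stationary distribution $\nu_Y$, characterised by
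\begin{equation}\label{nu}
\int(-1)^{\langle\eta,\xi\rangle}\nu_Y(\mathrm d\eta)=\PP_\xi(\tau'<\infty),\qquad\xi\text{ finite}.
\end{equation}

Our first result says that there is only one way to survive.

\begin{theorem}\label{T1}
For every $\pi\in\Pi$, the following are equivalent:
\begin{itemize}
\item[i)] $Z$ survives,
\item[ii)] $X$ survives,
\item[iii)] $Z$ has a stationary distribution other than $\delta_0$,
\item[iv)] $X$ has a stationary distribution which is not concentrated on its traps.
\end{itemize}
If they hold, there are $c,C>0$ such that, for both processes,
\begin{equation}\label{exp}
\PP_\eta(t<\tau<\infty)\le Ce^{-ct},\qquad\eta\in E,\ t\ge0.
\end{equation}
Moreover, $\liminf_{t\to\infty}t^{-d}\,\EE_\eta[\#\{x:Z_t(x)=1\}]>0$ for every $\eta\neq0$.
\end{theorem}

The equivalences of (i) with (iv) and of (ii) with (iii) are classical consequences of duality. The new one is that of (i) with (ii). Our second result rules out discontinuous phase transitions in every dimension.

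\begin{theorem}\label{T2}
For both processes and every $\eta\in\V$, the probability $\PP_\eta(\tau=\infty)$ is a continuous function of $\pi\in\Pi$. Consequently $\nu_Y$ is weakly continuous in $\pi$, the set of rates for which $Z$ survives is open in $\Pi$, and $Z$ and $X$ die out at every point of its boundary in $\Pi$.
\end{theorem}

Next, we determine the long term behaviour from an arbitrary initial state.

\begin{theorem}\label{T3}
Assume that $Z$ survives, and let $Y$ be $Z$ or $X$. Then $\nu_Y$ gives no mass to the traps and, for every $\eta\in E$,
\[
\PP_\eta(Y_t\in\cdot)\Longrightarrow\PP_\eta(\tau<\infty,\,Y_\tau\in\cdot)+\PP_\eta(\tau=\infty)\,\nu_Y\qquad\text{as }t\to\infty.
\]
In particular, every stationary distribution is a mixture of $\nu_Y$ and point masses at traps.
\end{theorem}

If $Z$ dies out, then Theorem \ref{T1} and \eqref{dual} show that, from any initial state and on any finite set, both processes agree with a trap with probability tending to one. Hence the long term behaviour is a dichotomy on all of $\Pi$.

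Let us compare these results with earlier work. Translation invariant stationary distributions were classified in \cite{BDD} and \cite{SS} for the models considered there. Complete convergence has been proved when a comparison with oriented percolation is available for a specific reason. Examples are the annihilating branching process without deaths \cite{BDD}, the threshold voter model (Handjani \cite{Ha}), the rebellious voter model with small competition parameter \cite{SS}, and perturbations of the voter model (Cox and Perkins \cite{CP}). Birkner et al.\ \cite{BCCGO,BCC} prove complete convergence and linear spreading for a discrete time model with a different annihilation rule and large range. Certain systems with single offspring are thinnings of monotone ones; see Sudbury and Lloyd \cite{SL} and Athreya and Swart \cite{AS}. Here the comparison with oriented percolation is deduced from survival alone.

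The neutral Neuhauser--Pacala model, the affine voter model and the rebellious voter model, as defined in \cite{SS}, are processes $X$ of parity-preserving type which depend on a competition parameter $\alpha$. Condition (iv) is then called \emph{coexistence}. The dual $Z$ is \emph{stable} if the state with one individual is positive recurrent modulo translations. For $d=1$, \emph{interface tightness} is the same property for $X$ and the state $1_{[1,\infty)}$.

\begin{corollary}\label{C1}
For each of these three models and every $\alpha\in(0,1)$,
\begin{itemize}
\item[i)] coexistence is equivalent to survival, and implies complete convergence,
\item[ii)] if $Z$ is stable, or if $d=1$ and interface tightness holds, then $Z$ dies out and there is no coexistence.
\end{itemize}
Furthermore, the set of $\alpha\in(0,1)$ for which coexistence holds is open.
\end{corollary}

This answers Questions Q1 and Q2 of Sturm and Swart \cite{SS} for $0<\alpha<1$. Swart \cite{Sw} had excluded coexistence in dimension one under a stronger form of interface tightness.

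As in \cite{BG}, the proof steers a sequence of seeds through space and time. Two ingredients replace monotonicity and positive correlations. First, a seed is not a fully occupied box, but a uniformly random vector added to the configuration. By linearity, the rest of the population cannot reduce the probability that such a seed produces an individual in a given region. Second, without positive correlations a surviving population might travel as a narrow packet in a random direction, leaving no choice to steer with. We exclude this by comparing time scales: a narrow packet needs of order $N^2$ times longer to travel $N$ times further, whereas of order $N$ attempts suffice to make it $N$ times wider.

We do not show that survival is monotone in any parameter, so a one-parameter family could have several critical points. Our arguments use linearity, and we make no claim for finite annihilation rates or for the other interactions of \cite{GPP}.

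\section{Proofs}

\subsection{Graphical construction and seeds.}

Let $B_L=[-L,L]^d\cap\Z^d$ and choose $R$ such that $A\subset B_R$ for all $A\in\mathcal O$. Distances and diameters refer to the supremum norm, and $|\cdot|$ is the Euclidean norm. To each $x\in\Z^d$ and $A\in\mathcal O$ we attach an independent Poisson process of \emph{marks} with rate $\pi_A$. At a mark we apply the corresponding transition of $Y$, which we call a \emph{move}. A move at $x$ is a linear map that only reads and changes sites of $x+B_R$. Composing the moves in $(s,t]$ gives linear maps $M_{s,t}$ which preserve $\V$, and $Y_t=M_{s,t}Y_s$. The transposed maps, run backwards in time, define $Y'$.

The \emph{probe} at $x$ is the linear form $\eta\mapsto\eta(x)$. The exception is $X$ in the parity-preserving case, where the probes at $x$ are the forms $\eta\mapsto\eta(x)+\eta(y)$, $|y-x|=1$. A site is \emph{active} if one of its probes equals 1. We note three facts. The traps are the configurations without active sites. A finite configuration whose active sites lie in a box vanishes outside that box. Every probe of $Y$ has the form $\langle\cdot,\xi\rangle$ with $\xi\in\V(Y')$.

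A move at $x$ has no effect unless $x+B_R$ contains an active site. Thus activity, like information, travels along sequences of marks with increasing times and consecutive positions at distance at most $2R+2$. By path counting, the probability that some such sequence in a time interval of length $t$ meets a given site and has diameter larger than $r$ is at most $Ce^{Ct-cr}$. We refer to this as \emph{finite speed}. We mostly use it for fixed $t$, for $r$ a small multiple of $\sqrt L$, and for all sites of $B_{4L}$ at once. The error is then $o(1)$ as $L\to\infty$, uniformly in the configuration.

Let $V_n$ be the space of elements of $\V$ which vanish outside $B_n$. Let $\phi$ be the probe $\eta(0)$, or $\eta(0)+\eta(e_1)$ in the exceptional case.

\begin{lemma}\label{word}
For every $n$ there are $m\ge n$, a linear map $F$, and finite sequences of moves $w_u$, $u\in V_n$, which only involve sites of $B_m$, such that
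\[
w_u\eta=F\eta+\phi(\eta)u\qquad\text{for all }\eta\in E.
\]
\end{lemma}

\begin{proof}
A birth on a neighbouring site followed by the death of the parent is a jump. So by (A2) we may use nearest neighbour jumps for $Z$. For $X$ we may use their transposes, which copy the value of a neighbour.

Put $\chi=1_{\{0\}}$ for $Z$. For $X$, put $\chi=1_{\{x_1\ge1\}}$ in the parity-preserving case and $\chi=\mathbf 1$ otherwise. For any $m'\ge1$, a fixed sequence of moves turns every $\eta$ into a configuration which equals $\phi(\eta)\chi$ plus a trap on $B_{m'}$. Indeed, for $Z$ we apply an outward jump at each site of $B_{m'}\setminus\{0\}$, in order of increasing $\ell^1$ norm. For $X$ we copy $\eta(0)$ over the box, or in the parity-preserving case we copy $\eta(0)$ over its part $\{x_1\le0\}$ and $\eta(e_1)$ over the rest. Moves are linear and fix the traps. It therefore suffices to find $\zeta$ such that every $\zeta+u$, $u\in V_n$, can be reached from $\chi$ by finitely many moves, and then to take $m'$ large.

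For $Z$ take $\zeta=1_{\{(n+1)e_1\}}$. Jumps connect any two finite configurations of the same size, and can also reduce the size by two. An isolated individual can change the size by $\#A-1$. This number is positive for some $A$, and it is odd for some $A$ unless parity is preserved. Hence $\zeta+u$ can be reached.

Consider $X$ with $d\ge2$. We may assume that the sites $\pm(n+2)e_1$ carry different values; if $\chi=\mathbf 1$, we first use a move with $\#A$ even. Visit the sites $x$ of $B_n$ in lexicographic order. Each time, copy the value $u(x)$ from one of these two reservoirs over the connected set formed by $B_{n+1}\setminus B_n$, the site $x$ and the sites not yet visited. Finally copy $0$ over $B_{n+1}\setminus B_n$.

Consider $X$ with $d=1$, and take $\zeta=\chi$. Copying acts on the interfaces between zeros and ones by annihilating jumps, so we only need to be able to create pairs of interfaces. If some $\#A$ is even, the corresponding move does this inside a long block of ones. Otherwise (A1) and (A3) provide $A$ with $\max A\ge2$. The corresponding move at $1-\max A$ creates two new interfaces in $1_{[1,\infty)}$, and the same can be done near any isolated interface.
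\end{proof}

A \emph{trial of size $n$} at the origin during $(t,t+1]$ is defined as follows. Let $q_u>0$ be the probability that the marks in $B_{m+R}\times(t,t+1]$ are exactly the moves of $w_u$, in this order. The trial \emph{succeeds with label $u$} if this happens and an independent coin with success probability $\min_{u'}q_{u'}/q_u$ shows heads. A trial succeeds with a probability $p_n>0$ which is continuous in $\pi$. Given success, its label $U$ is uniform on $V_n$ and independent of all other marks, and
\[
Y_{t+1}=\eta'+\phi(Y_t)U,
\]
where $\eta'$ does not depend on $U$. Neither does the evolution outside $B_m$ during the trial. Using translations and $\mathbb G$, we can make a trial at any probe. A \emph{seed} of $Y$ is a successful trial whose probe equals 1 when it starts.

Suppose that $Y_0=\eta+U$, with $U$ uniform on $V_n$ and independent of the marks. The \emph{shadow} of this seed is
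\[
S_t=\{x:\ x\text{ is active for }M_{0,t}u\text{ for some }u\in V_n\}.
\]
It depends only on the marks, and at time $t$ the label $U$ influences only probes at sites of $S_t$. Define
\[
\mathcal N=\{u\in\V:M_{0,t}u=0\text{ for large }t\},\qquad\varrho_n=\dim V_n/(V_n\cap\mathcal N),\qquad\varepsilon_n=\EE[2^{-\varrho_n}].
\]
The space $M_{0,t}V_n$ has dimension at least $\varrho_n$, and probes separate its elements. So at any time $\rho$ which does not depend on $U$, and given the marks, at least $\varrho_n$ probes at sites of $S_\rho$ take independent uniform values on $Y_\rho$. In particular, whatever $\eta$ is,
\begin{equation}\label{key}
\PP(Y_\rho\text{ has no active site in }S_\rho)\le\varepsilon_n.
\end{equation}

\begin{lemma}\label{rank}
If $Y$ survives, then $\varrho_n\uparrow\infty$ almost surely, and hence $\varepsilon_n\to0$.
\end{lemma}

\begin{proof}
The limit $\varrho=\dim\V/\mathcal N$ is invariant under spatial shifts of the marks, so it is almost surely constant. Suppose it is finite, and choose $n$ with $\PP(\varrho_n=\varrho)\ge1/2$. When $\varrho_n=\varrho$, the space $V_n$ maps onto $\V/\mathcal N$. Thus $\PP(\eta'+U\in\mathcal N)\ge2^{-\varrho-1}$ for every $\eta'\in\V$. Making a trial at a non-zero probe, we obtain $\PP_\eta(\tau<\infty)\ge p_n2^{-\varrho-1}$ for all $\eta\in\V$. By L\'evy's zero-one law $Y$ dies out, a contradiction.
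\end{proof}

A \emph{round} is a family of simultaneous trials of size $n$. Every site tosses a fair coin. If it gets heads, while all other sites within distance $2(m+R)$ get tails, a trial is made there with an orientation chosen uniformly in $\mathbb G$. These trials use disjoint sets of marks, so the labels of the successful ones are independent.

\begin{lemma}\label{sow}
Assume that $Y$ survives. There is $c_0>0$ such that for every large $n$ one can find an integer $\Delta\ge2$ for which the following holds for all large $L$. Let $Y_0$ be arbitrary, let $t\in[\Delta-1,2\Delta]$, and hold a round during $(t,t+1]$.
\begin{itemize}
\item[a)] For $D\subset B_{2L}$, the probability that $Y_t$ has an active site in $D$, but the round has no seed within distance $\sqrt L$ of $D$, is at most $\varepsilon_n$.
\item[b)] If $Y_0$ has two active sites at distance at least $10\sqrt L$, then with probability at least $c_0$ the round has a seed within distance $2\sqrt L$ of each.
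\end{itemize}
\end{lemma}

\begin{proof}
Choose $K$ so that any $K$ distinct probes include the probe of a successful trial of the round with probability at least $1-\varepsilon_n/4$. By Lemma \ref{rank}, choose $n'$ so that $\varrho_{n'}$ fair coins give fewer than $K$ heads with probability at most $\varepsilon_n/4$. Then choose $\Delta$ with $(1-p_{n'})^{\Delta-1}\le\varepsilon_n/4$.

At each of the times $0,\dots,\Delta-2$, until the first success, start a trial of size $n'$ at a non-zero probe within distance $\sqrt L/2$ of $D$, if there is one. If $Y_t$ has an active site in $D$, then by finite speed there is always one, up to an event of probability $o(1)$. All $\Delta-1$ trials are made and fail with probability at most $\varepsilon_n/4$. After a success, $Y_t$ has at least $K$ non-zero probes in the shadow of that seed, except with probability $\varepsilon_n/4$. By finite speed these probes lie within $\sqrt L$ of $D$. The round is independent of $Y_t$, and (a) follows.

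For (b), fix $n_0$ with $\varepsilon_{n_0}\le1/2$. Let $x$ be active, and make a trial of size $n_0$ at a non-zero probe at $x$. By \eqref{key} and finite speed, $Y_t$ has an active site within $\sqrt L$ of $x$ with probability at least $p_{n_0}/2-o(1)$. By (a), for large $n$, there is a seed within $2\sqrt L$ of $x$ with probability at least $p_{n_0}/3$. By finite speed, the events for the two given sites are independent up to an error $o(1)$. So we may take $c_0=p_{n_0}^2/10$.
\end{proof}

From now on, round $j$ is held during $(j\Delta-1,j\Delta]$. Let $\mathcal G_j$ contain all marks and coins up to time $j\Delta$, except that for the successful trials of round $j$ it records only position, orientation and the fact of success. The positions of the seeds in rounds $1,\dots,j$ are $\mathcal G_j$-measurable. Given $\mathcal G_j$, the labels of round $j$ are independent and uniform, and the later marks have their original law. Hence what we say about $Y_0=\eta+U$, which we regard as a seed at the origin in round $0$, applies to every later seed.

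Let $\sigma_L=\inf\{t:S_t\not\subset B_L\}$. A \emph{step} from a seed is specified by a bounded stopping time $\sigma\le\sigma_L$ of the subsequent marks. It ends with round $J=\lceil\sigma/\Delta\rceil+1$.

\begin{lemma}\label{step}
In the setting of Lemma \ref{sow}, let $Y_0=\eta+U$. For large $L$ and any step, the following has probability at least $1-3\varepsilon_n$: the set $S_\sigma$ is not empty, the shadow stays within $\sqrt L$ of $S_\sigma$ during $[\sigma,J\Delta]$, and round $J$ has a seed within $2\sqrt L$ of $S_\sigma$.
\end{lemma}

\begin{proof}
Use finite speed, \eqref{key} at time $J\Delta-1$, and Lemma \ref{sow}(a) from time $\sigma$, with $D$ the $\sqrt L$-neighbourhood of $S_\sigma$.
\end{proof}

\subsection{A surviving population is not narrow.}

The essential point in the next statement is that $\gamma$ does not depend on $n$.

\begin{proposition}\label{wide}
If $Y$ survives, there is $\gamma\in(0,1)$ such that, for every large $n$, there are arbitrarily large $L$ with
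\[
a(L):=\PP\big(\diam S_t\ge\gamma L\text{ for some finite }t\le\sigma_L\big)\ge\gamma.
\]
\end{proposition}

\begin{proof}
We choose a large integer $N$, put $\gamma=N^{-6}$, and take any large $n$ with $\varepsilon_n\le\gamma$. The constants $c,c_1,C$ below do not depend on $N$, $n$ or $L$. Assume for contradiction that $a(L)<\gamma$ for all large $L$.

As long as the shadow is non-empty and contained in $B_L$, a trial of large size makes it leave $B_L$ within unit time with probability bounded away from zero. Hence $\PP(\sigma_L<\infty)\ge1-\varepsilon_n$. Since $\sigma_L$ is the time of a mark, its law has no finite atoms, and we can choose $t(L)$ with $\PP(\sigma_L\le t(L))=1/2$. By finite speed, $t(L)\to\infty$.

Consider a step at scale $L$ from a seed at $z$. Let $z+y$ be a uniformly chosen point of its shadow at time $\sigma$, with $y=0$ if the shadow is empty, so that $y\in B_{2L}$. By Lemma \ref{step} and our assumption, the following has conditional probability at least $1-4\gamma$:
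\begin{equation}\label{follow}
\begin{gathered}
\text{the shadow stays in $z+B_{2L}$ during the step,}\\
\text{and the last round has a seed within $2\gamma L$ of $z+y$.}
\end{gathered}
\end{equation}
We start the next step from such a seed. If there is none, we complete the sequence of pairs $(y,\sigma)$ with independent copies.

\smallskip
\emph{Travelling is slow.} We claim that, for large $L$,
\begin{equation}\label{slow}
t(NL)\ge cN^2t(L).
\end{equation}
Start from $Y_0=U$ and make $k=\lfloor c_1N^2\rfloor$ successive steps with $\sigma=\sigma_L\wedge t(L)$. The pairs $(y,\sigma)$ are i.i.d., $y$ is symmetric, and $\PP(\sigma=t(L))=1/2$. Take $c_1$ small and $N$ large. By Kolmogorov's inequality and the law of large numbers, with probability at least $4/5$ the partial sums of the $y$'s stay in $B_{NL/8}$ and the total duration exceeds $kt(L)/4$. If in addition \eqref{follow} holds for each step, then all the boxes $z+B_{2L+1}$ lie in $B_{NL/2}$.

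Suppose that the exit time $\rho=\sigma_{NL}$ of the \emph{initial} shadow falls during the step from $z$, that $z+B_{2L+1}\subset B_{NL/2}$, and that the shadow of this step has so far stayed in $z+B_{2L}$. Up to this time, the label of the seed at $z$ influences the configurations $M_{0,t}u$, $u\in V_n$, only inside $z+B_{2L}$. So neither this event nor the value of $\rho$ on it depends on that label. By \eqref{key}, outside an event of probability $\varepsilon_n$, the configuration $Y_\rho=M_{0,\rho}U$ then has an active site in $B_{NL/2}$. This site belongs to the initial shadow, whose diameter at time $\rho$ is therefore at least $NL/2$. The latter event has probability at most $a(NL)<\gamma$. Altogether,
\[
\PP\big(\sigma_{NL}\le kt(L)/4\big)\le\tfrac15+4k\gamma+k\varepsilon_n+\gamma<\tfrac12,
\]
which gives \eqref{slow}.

\smallskip
\emph{Widening is fast.} Let $W(r)$ be the supremum, over $Y_0\in\V$, of the expected time until $Y$ either dies or has two active sites at distance at least $r$. Trials of large size show that $W(r)<\infty$. We claim that, for large $L$,
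\begin{equation}\label{fast}
W(20NL)\le CN\big(W(20L)+N^4t(L)\big).
\end{equation}
Suppose that $Y_0$ has two active sites at distance at least $20L$, say in the first coordinate. By Lemma \ref{sow}(b), with probability at least $c_0$ round 1 has two seeds whose first coordinates differ by at least $19L$. We make steps from both seeds simultaneously, with the common stopping time $\sigma=\sigma_L\wedge\sigma_L'\wedge t(L)$, where primes refer to the left seed.

While the two seeds are more than $6L$ apart, their shadows up to $\sigma$ use disjoint sets of marks. The differences $y_1-y_1'$ of first coordinates in successive steps are then i.i.d., symmetric and bounded by $4L$. They also satisfy $\PP(|y_1-y_1'|\ge L/2)\ge c$. Indeed, $\sigma=\sigma_L$ with probability at least $1/4$, so $y\notin B_{L/2}$ with probability at least $1/4-\gamma$, and the law of $(y,y')$ is invariant under $\mathbb G\times\mathbb G$.

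By optional stopping, the random walk with these increments exceeds $20NL$ before going below $-10L$ with probability at least $c/N$, and it leaves this interval after at most $CN^2$ steps on average. For large $N$ it therefore exits upwards within $N^4$ steps with probability at least $c/(2N)$. During $N^4$ double steps, \eqref{follow} fails with probability at most $8N^4\gamma=8N^{-2}$. If it does not fail, the separation of the seeds follows the walk up to an error $4N^4\gamma L\le L$, and in particular stays above $6L$.

Consequently, with probability at least $c/N$, for a new $c$, the process has two active sites at distance at least $20NL$ by time $2N^4t(L)$. If this attempt fails, we wait until $Y$ dies or again has width $20L$, and repeat. This proves \eqref{fast}.

\smallskip
\emph{Conclusion.} Put $L_j=N^jL_0$ with $L_0$ large, and $s_j=W(20L_j)/t(L_j)$. By \eqref{slow} and \eqref{fast},
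\[
s_{j+1}\le\frac CN\,(s_j+N^4).
\]
If $N\ge3C$, then $s_j\le N^4$ for large $j$. For large $N$, \eqref{slow} now gives $t(L_{j+5})\ge N^5t(L_j)\ge10\,W(20L_j)$. Start from $Y_0=U$. By Markov's inequality, with probability at least $9/10-\varepsilon_n$ the active set of $Y$, and hence the shadow, reaches diameter $20L_j\ge\gamma L_{j+5}$ by time $t(L_{j+5})$. With probability $1/2$ the shadow has not left $B_{L_{j+5}}$ by that time. Thus $a(L_{j+5})\ge2/5-\varepsilon_n>\gamma$, a contradiction.
\end{proof}

\subsection{A finite size criterion.}

Fix parameters $n,\Delta,\gamma,T$ and $L\ge4(m+R)$. Let $\sigma^*$ be the first time at which the shadow is empty, leaves $B_L$ or has diameter at least $\gamma L$. Consider the step with $\sigma=\sigma^*\wedge T$. It lasts $J\le\bar J:=\lceil T/\Delta\rceil+1$ rounds.

For $1\le k\le\bar J$, let $\Gamma^k$ be the set of positions of the seeds of the process $M_{0,t}U$ in round $J\wedge k$, provided that the shadow stays in $B_{2L}$ until this round starts. Otherwise put $\Gamma^k=\emptyset$. Write $\Gamma=\Gamma^{\bar J}$. These sets lie in $B_{2L}$. Like $J$, they are determined by $U$ and by the marks and coins in $B_{3L}\times(0,\bar J\Delta]$.

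We say that $\mathbf C(\beta,\delta)$ holds if, for some choice of the parameters,
\begin{equation}\label{crit}
\max_k\PP(\Gamma^k=\emptyset)<\delta,\qquad\PP(J=\bar J)>\beta,\qquad\min_{|v|=1}\EE\Big[\max_{y\in\Gamma}v\cdot y\,;\,\Gamma\ne\emptyset\Big]>\beta L.
\end{equation}
Since only a bounded space-time box is involved, this is an open condition on $\pi$.

\begin{proposition}\label{P2}
If $Y$ survives, there is $\beta>0$ such that $\mathbf C(\beta,\delta)$ holds for every $\delta>0$.
\end{proposition}

\begin{proof}
Take $\gamma$ from Proposition \ref{wide}, a large $n$ with $3\varepsilon_n<\delta$, the integer $\Delta$ of Lemma \ref{sow}, and a large $L$ with $a(L)\ge\gamma$. The first inequality in \eqref{crit} follows from Lemma \ref{step}, applied to the stopping times $\sigma\wedge(k-1)\Delta$. The time $\sigma^*$ is finite and has no atoms, so we may choose $T$ with $\PP(\sigma^*>T)=\gamma/2$. Then
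\[
\PP(J=\bar J)\ge\gamma/2\qquad\text{and}\qquad\PP(\diam S_\sigma\ge\gamma L)\ge\gamma/2.
\]
On the last event there are two probes at distance at least $\gamma L$, neither of which vanishes identically on $M_{0,\sigma}V_n$. Two non-zero linear forms of $U$ both equal 1 with probability at least $1/4$. Lemma \ref{sow}(b) and finite speed give
\[
\PP(\diam\Gamma\ge\gamma L/2)\ge c_0\gamma/10.
\]
The law of $\Gamma$ is $\mathbb G$-invariant. Hence the expectation in \eqref{crit} is half the expected width of $\Gamma$ in direction $v$, and it is unchanged when $v$ is replaced by $gv$, $g\in\mathbb G$. In at least one of the directions $gv$, the width is at least $d^{-1/2}\diam\Gamma$. So the expectation is at least $c_0\gamma^2L/(40\sqrt d\,\#\mathbb G)$, and the constant in front of $L$ does not depend on $\delta$.
\end{proof}

Let $Y_0=\eta+U$, let $H$ be an integer and put $\Theta=H^2\bar J$. For $i\in\Z^d$ and $k\ge0$, call $(i,k)$ \emph{wet} if $Y$ has a seed in round $k\Theta$ at a site $z$ with $|z-HLi|\le HL$. An edge from $(i,k)$ to $(i',k+1)$, where $|i-i'|=1$, is \emph{bad} if its first end is wet and its second end is not.

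\begin{proposition}\label{P3}
For all $\beta>0$ and $\epsilon\in(0,1)$ there are $H$ and $\delta>0$, depending only on $\beta,\epsilon,d$, with the following property. If \eqref{crit} holds, then any $r$ given edges are all bad with probability at most $\epsilon^r$.
\end{proposition}

\begin{proof}
\emph{One edge.} Condition on $\mathcal G_{k\Theta}$ and suppose that $(i,k)$ is wet. Starting from a seed that witnesses this, we follow a \emph{lineage} of seeds towards the target $z^*=HLi'$.

From a seed at $z$, make the step defined above, cut short at round $(k+1)\Theta$ if necessary. Let $v$ be a unit vector pointing from $z$ to $z^*$. For a configuration $\zeta$, let $\Phi(\zeta)$ be the maximum of $v\cdot y$ over those $y\in B_{2L}$ for which the last round of the step has a successful trial at $z+y$ whose probe equals 1 on $\zeta$. We set $\max\emptyset=-\infty$. The next seed is one which attains this maximum when $\zeta$ is the state of $Y$ at the start of that round. We abandon the lineage if there is no such seed, if the shadow leaves $z+B_{2L}$ before that round, or if the new seed is at Euclidean distance more than $3HL$ from $z^*$.

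At the start of the last round, the state of $Y$ has the form $\zeta_0+MU$. Here $U$ is the label of the current seed, $M$ is the flow since that seed, and $\zeta_0$ does not depend on $U$. Probes are linear, so $\Phi(\zeta+\zeta')\le\max(\Phi(\zeta),\Phi(\zeta'))$. Let $h$ minimise $u\mapsto\Phi(\zeta_0+Mu)$ over all labels, and put $\widetilde U=U+h$. Since $M\widetilde U=(\zeta_0+MU)+(\zeta_0+Mh)$, we obtain
\begin{equation}\label{dom}
\Phi(M\widetilde U)\le\Phi(\zeta_0+MU).
\end{equation}
Moreover $\widetilde U$ is uniform and independent of $\zeta_0$ and of the marks. We call the variables $J,\Gamma^1,\dots,\Gamma^{\bar J}$, computed from $\widetilde U$ and centred at $z$, the \emph{outcome} of the step. If the step is cut short, we complete its marks with independent ones for this purpose. The outcome has the law appearing in \eqref{crit}, whatever the rest of the population is. By \eqref{dom}, if no $\Gamma^k$ is empty then the next seed exists. If also the step is not cut short, it advances in direction $v$ by at least $L\chi$, where $\chi=\max_{y\in\Gamma}v\cdot y/L$. We set $\chi=0$ if $\Gamma=\emptyset$.

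Put $k_1=\lceil2H^2/\beta\rceil$. Consider the first $k_1$ outcomes, completed by independent copies once the lineage has ended. Call the lineage \emph{unlucky} if one of the following occurs:
\begin{itemize}
\item[1)] in one of these outcomes, some $\Gamma^k$ is empty,
\item[2)] fewer than $H^2$ of them have $J=\bar J$,
\item[3)] $\sum_{j_1<j\le j_2}\chi_j\le\beta(j_2-j_1)/2-H/4$ for some $0\le j_1<j_2\le k_1$.
\end{itemize}
We have $|\chi_j|\le2\sqrt d$, and the conditional mean of $\chi_j$ exceeds $\beta$. By the Azuma--Hoeffding inequality, for any adapted choice of the directions, the probability of being unlucky is at most
\[
\epsilon_1:=k_1\delta'+e^{-\beta H^2}+k_1^2e^{-\beta H/(16d)},
\]
where $\delta'$ bounds the probability of (1) for a single outcome. In fact each step uses only one set $\Gamma^k$, with $k$ the minimum of $\bar J$ and the number of rounds left before the deadline, which is known when the step starts. From now on we read (1) as referring to this set only. Then $\delta'=\delta$, and $\epsilon_1$ can be made arbitrarily small by choosing first $H$ large and then $\delta$ small.

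Suppose that the lineage is not unlucky, and let $D_j$ be the Euclidean distance of its $j$-th seed from $z^*$. Then $D_0\le2HL$ and $|D_j-D_{j-1}|\le2\sqrt dL$. For a step that is not cut short and has $D_{j-1}\ge HL/4$,
\[
D_j\le D_{j-1}-L\chi_j+\frac{2dL^2}{D_{j-1}}\le D_{j-1}-L\chi_j+\frac{\beta L}4,
\]
provided $H\ge32d/\beta$. We sum this inequality since the last visit to $[0,HL/4)$, or since the start if there is none. As (3) does not occur, and allowing for one final step that is cut short, we find
\[
D_j\le\max\Big(2HL-\frac{\beta L(j-1)}4,\ \frac{HL}4\Big)+\frac{HL}4+4\sqrt dL.
\]
For large $H$ this is at most $3HL$, so the lineage is not abandoned. It reaches round $(k+1)\Theta$ after at least $H^2$ and at most $k_1$ steps, and at that point $D_j\le HL$. Thus the edge is not bad.

\smallskip
\emph{Several edges.} Take edges that start at wet sites of level $k$ and whose end points $i'$ are at mutual distances larger than $8$. All boxes $z+B_{3L}$ used by a lineage lie within Euclidean distance $4HL$ of its target, so different lineages use disjoint regions. We run the lineages simultaneously and keep the labels of their current seeds unexposed. In each period $(j\Delta,(j+1)\Delta]$ we expose the randomness in the following order.
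\begin{itemize}
\item[a)] We expose the marks and coins of the period, except for the labels and marks of the successful trials in its round. Their restrictions to the boxes of different lineages are independent of each other and of the past.
\item[b)] We expose the label of each current seed whose shadow has left $z+B_{2L}$ before the round. Each remaining current label has influenced the configuration only inside its own box $z+B_{2L}$.
\item[c)] For each step which ends with this round, $h$ is now known. We expose the variables $\widetilde U=U+h$, which are independent and uniform. They determine the new seeds.
\item[d)] We expose all labels of the round except those of the new seeds.
\end{itemize}
By induction, the unexposed labels remain independent and uniform. Each piece of data that enters an outcome is, when exposed, independent of everything exposed before. Equivalently, each step reads its marks, its coins and its $\widetilde U$ from an independent copy which is assigned to it when it starts. Hence, if we list the steps of all lineages in order of starting time, each outcome has the law in \eqref{crit}, conditionally on the earlier outcomes and on the lineages, directions and deadlines of the steps up to the present one.

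For each lineage, consider the supremum, over all adapted future choices, of the conditional probability of being unlucky. Along our list this is a non-negative supermartingale which starts at a value at most $\epsilon_1$. Only one of these supermartingales changes at each step, so their product is a supermartingale too. Thus $r'$ such edges are all bad with conditional probability at most $\epsilon_1^{r'}$, given $\mathcal G_{k\Theta}$.

Any set of edges from level $k$ contains a fraction at least $1/(2d\,17^d)$ which is separated as above. Moreover, the set of bad edges from level $k$ is $\mathcal G_{(k+1)\Theta}$-measurable. We conclude by conditioning level by level, having arranged that $\epsilon_1\le\epsilon^{2d\,17^d}$.
\end{proof}

The next lemma is the usual contour argument (see Durrett \cite{Du}). We include the proof because the edges are not independent.

\begin{lemma}\label{contour}
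Let $\epsilon'\in(0,1/2)$, and suppose that the conclusion of Proposition \ref{P3} holds with $\epsilon$ small enough in terms of $\epsilon'$. If the $\ell^1$ norm $j$ of $i$ satisfies $j\le k/3$ and $j\equiv k$ modulo 2, then $(i,k)$ is wet with probability at least $1-\epsilon'$.

Moreover, let $K$ be the first level that cannot be reached from $(0,0)$ along edges which are not bad and lie over the first coordinate axis. Then $\PP(K<\infty)\le\epsilon'$ and $\PP(k\le K<\infty)\le2^{-k}$.
\end{lemma}

\begin{proof}
Choose a self-avoiding nearest neighbour path $\psi:\Z\to\Z^d$ with $\psi(0)=0$ and $\psi(j)=i$. The map $(a,b)\mapsto(\psi(a-b),a+b)$ embeds the oriented quadrant in our graph. The point $(i,k)$ is the far corner of a rectangle whose sides $(k\pm j)/2$ have ratio at most 2.

Every vertex that can be reached from the origin along edges which are not bad is wet. So if $(i,k)$ is not wet, the outer boundary of this set of vertices contains a self-avoiding dual path from the left or top side of the rectangle to its bottom or right side. Each downward or rightward step of this path crosses a bad edge. If the path has length $l$, the bound on the ratio of the sides implies that it has at least $l/3$ such steps, and that it starts within distance $2l$ of the origin or of the far corner. The probability of this is at most $\sum_{l\ge2}4l\,3^l\epsilon^{l/3}$.

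Similarly, on $\{k\le K<\infty\}$ there is such a path of length at least $k$ between the two axes of the quadrant. Summing the same bound over $l\ge k$ gives the second statement.
\end{proof}

\begin{proposition}\label{P4}
Assume that $Y$ survives. For every $\epsilon>0$ there are $\ell$ and $c>0$ such that, for all $\eta\in E$,
\[
\limsup_{t\to\infty}\ \sup_{|z|\le ct}\ \PP_\eta\big(\tau>t,\ Y_t\text{ has no active site in }z+B_\ell\big)\le\epsilon.
\]
\end{proposition}

\begin{proof}
We may assume $\epsilon<1$. By Propositions \ref{P2} and \ref{P3}, choose the parameters so that Lemma \ref{contour} holds with $\epsilon'=\epsilon/2$. Until $\tau$, each round has a seed with conditional probability bounded away from zero. So on $\{\tau=\infty\}$ there is almost surely a first round with a seed. Choose one of its seeds as the origin of the block construction.

Let $k$ be the first level whose round starts after time $t$. If $c$ is small, $t$ is large and $|z|\le ct$, there is a vertex $(i,k)$ as in Lemma \ref{contour} whose ball lies within distance $3HL$ of $z$. With probability at least $1-\epsilon/2$ it is wet. In that case $Y$ has an active site in $z+B_{3HL}$ at some time in $[t,t+\Theta\Delta]$. By finite speed, if $\ell$ is large, $Y_t$ then has an active site in $z+B_\ell$, outside an event of probability $\epsilon/2$. Finally, $\PP_\eta(t<\tau<\infty)\to0$.
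\end{proof}

\subsection{Proof of Theorems \ref{T1} \& \ref{T2}.}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $Y$ survives. By Proposition \ref{P4}, there are $\eta$ and $\ell$ such that $Y_t$ has an active site in $B_\ell$ with probability bounded away from zero for large $t$. Hence one of the finitely many probes $\langle\cdot,\xi\rangle$ in $B_\ell$ satisfies $\limsup_t\PP_\eta(\langle Y_t,\xi\rangle=1)>0$. By \eqref{dual},
\[
\PP_\eta(\langle Y_t,\xi\rangle=1)\le\PP_\xi(\tau'>t).
\]
Since $\xi\in\V(Y')$, the process $Y'$ survives. This proves that (i) and (ii) are equivalent.

The same inequality shows that $Y'$ survives if $Y$ has a stationary distribution which is not concentrated on traps. Conversely, if $Y'$ survives then $\nu_Y$ is such a distribution, by \eqref{nu} and because the traps of $Y$ are orthogonal to $\V(Y')$. Thus all four statements are equivalent.

For \eqref{exp}, wait for a seed and start the block construction from it. If the variable $K$ of Lemma \ref{contour} is finite, this is known at a stopping time of $(\mathcal G_j)$. We then wait for another seed and start again. Each attempt has $K=\infty$, and hence $\tau=\infty$, with conditional probability at least $1/2$. The waiting times, stopped at $\tau$, and the durations of failed attempts have uniform exponential tails. On $\{\tau<\infty\}$, the time $\tau$ is bounded by the sum of a geometric number of such terms, which gives \eqref{exp}.

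Finally, any $\eta\ne0$ produces a seed for $Z$ with positive probability, so $\PP_\eta(\tau=\infty)>0$. Apply Proposition \ref{P4} with $\epsilon<\PP_\eta(\tau=\infty)$ and sum over $z$ to obtain the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By finite speed, $\PP_\eta(\tau>t)$ is continuous in $\pi$ for finite $\eta$. Its decreasing limit $\theta(\pi)=\PP_\eta(\tau=\infty)$ is therefore upper semicontinuous. It remains to prove lower semicontinuity at a point $\pi$ where $Y$ survives.

Fix $\epsilon'\in(0,1/2)$. Take $\beta$ from Proposition \ref{P2}, then $\epsilon$ from Lemma \ref{contour}, and then $H$ and $\delta$ from Proposition \ref{P3}. Condition \eqref{crit} holds at $\pi$ for some parameters, and hence it holds in a neighbourhood of $\pi$ with the same parameters. Throughout this neighbourhood, a process which has produced a seed is never trapped with conditional probability at least $1-\epsilon'$. Therefore
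\[
\theta(\pi')\ge(1-\epsilon')\,\PP^{\pi'}_\eta(\text{one of the first $j$ rounds has a seed}).
\]
The last probability is continuous in $\pi'$. At $\pi'=\pi$, its limit as $j\to\infty$ is at least $\theta(\pi)$. Hence $\liminf_{\pi'\to\pi}\theta(\pi')\ge(1-\epsilon')\theta(\pi)$, and $\theta$ is continuous.

The continuity of $\nu_Y$ follows from \eqref{nu}, whose right-hand side vanishes identically when $\xi\notin\V(Y')$. The survival set is open because it is a union of sets $\{\theta>0\}$. By Theorem \ref{T1} it is the same set for $Z$ and $X$.
\end{proof}

\subsection{Proof of Theorem \ref{T3} \& Corollary \ref{C1}.}

\begin{proof}[Proof of Theorem \ref{T3}]
By Theorem \ref{T1}, both $Y$ and $Y'$ survive. Average \eqref{nu} over $\xi$ in the space $V_n$ of $Y'$. The result says that $\eta$ is orthogonal to this space with $\nu_Y$-probability equal to the quantity $\varepsilon_n$ of $Y'$. Traps are orthogonal to it, so by Lemma \ref{rank} they have no mass.

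For the convergence we randomise a parity at many separate places, as in \cite{BDD,SS}. Fix a finite $\xi$ and write $t=2s+1$. Run $Y'$ backwards from $\xi$ at time $t$. Then
\[
\langle Y_t,\xi\rangle=\langle M_{s,s+1}Y_s,\,Y'_s\rangle,
\]
where $Y_s$, $Y'_s$ and $M_{s,s+1}$ are independent. Given $\epsilon>0$, take $\ell$ as in Proposition \ref{P4} for both processes, and put $n=2\ell+1$. Fix $3k$ boxes $z_j+B_\ell$, so far apart that trials of size $n$ in different boxes use disjoint sets of marks.

Consider the event $G_s=\{\tau>s,\ Y'_s\ne0\}$. By Markov's inequality, outside a part of $G_s$ of probability at most $6\epsilon+o(1)$ as $s\to\infty$, each of $Y_s$ and $Y'_s$ has active sites in at least $2k$ of the boxes. Then at least $k$ boxes contain active sites of both. In each of these boxes make a trial during $(s,s+1]$ at a non-zero probe of $Y_s$. If one succeeds, its label $U$ is uniform on a space which contains all elements of $\V(Y)$ supported in $z_j+B_{\ell+1}$. Since $Y'_s$ has an active site in $z_j+B_\ell$, the variable $\langle U,Y'_s\rangle$ is uniform on $\{0,1\}$. Hence so is $\langle Y_t,\xi\rangle$, and
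\[
\limsup_{t\to\infty}\Big|\EE\big[(-1)^{\langle Y_t,\xi\rangle};G_s\big]\Big|\le6\epsilon+(1-p_n)^k.
\]
Letting $k\to\infty$ and then $\epsilon\to0$, we see that the left-hand side is zero. On $\{Y'_s=0\}$ the sign equals 1, and on $\{\tau\le s\}$ we have $Y_t=Y_\tau$. Therefore
\[
\lim_{t\to\infty}\EE_\eta\big[(-1)^{\langle Y_t,\xi\rangle}\big]=\EE_\eta\big[(-1)^{\langle Y_\tau,\xi\rangle};\tau<\infty\big]+\PP_\eta(\tau=\infty)\,\PP_\xi(\tau'<\infty).
\]
The functions $(-1)^{\langle\cdot,\xi\rangle}$ span the local functions, so \eqref{nu} gives the convergence. The last assertion follows by integrating over $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
By formulas (1.5)--(1.7) of \cite{SS}, each of the three models is a process $X$ for a parity-preserving family $\mathcal O$ which does not depend on $\alpha\in(0,1)$, with rates that are continuous in $\alpha$. Assumptions (A1) and (A2) hold. So does (A3), since the definitions in \cite{SS} exclude the one-dimensional nearest neighbour case. Part (i) and the last statement follow from Theorems \ref{T1}--\ref{T3}.

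For (ii), suppose that $Z$ survives, which is equivalent to coexistence. Started from one individual, $Z$ is never trapped, so it converges to $\nu_Z$ by Theorem \ref{T3}. This law is translation invariant and gives no mass to $0$, so it is concentrated on infinite configurations. Thus the probability that $Z_t$ consists of one individual tends to zero, and $Z$ is not stable. For $d=1$, the same argument applied to $X$ started from $1_{[1,\infty)}$ shows that interface tightness fails.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} S.R. Athreya and J.M. Swart. Systems of branching, annihilating, and coalescing particles. \emph{Electron. J. Probab.} 17 (2012).
\bibitem{BGr} C. Bezuidenhout and L. Gray. Critical attractive spin systems. \emph{Ann. Probab.} 22 (1994), 1160--1194.
\bibitem{BG} C. Bezuidenhout and G. Grimmett. The critical contact process dies out. \emph{Ann. Probab.} 18 (1990), 1462--1482.
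\bibitem{BCC} M. Birkner, A. Callegaro and J. \v Cern\'y. Linear spreading speed in non-monotone population models. arXiv:2607.08914 (2026).
\bibitem{BCCGO} M. Birkner, A. Callegaro, J. \v Cern\'y, N. Gantert and P. Oswald. Survival and complete convergence for a branching annihilating random walk. \emph{Ann. Appl. Probab.} 34 (2024).
\bibitem{BDD} M. Bramson, W.-D. Ding and R. Durrett. Annihilating branching processes. \emph{Stochastic Process. Appl.} 37 (1991), 1--17.
\bibitem{BrG} M. Bramson and L. Gray. The survival of branching annihilating random walk. \emph{Z. Wahrsch. Verw. Gebiete} 68 (1985), 447--460.
\bibitem{CT} J. Cardy and U.C. T\"auber. Field theory of branching and annihilating random walks. \emph{J. Stat. Phys.} 90 (1998), 1--56.
\bibitem{CP} J.T. Cox and E.A. Perkins. A complete convergence theorem for voter model perturbations. \emph{Ann. Appl. Probab.} 24 (2014), 150--197.
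\bibitem{Du} R. Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12 (1984), 999--1040.
\bibitem{GPP} A. Gonz\'alez Casanova, J.C. Pardo and J.L. P\'erez. Branching processes with interactions: sub-critical cooperative regime. arXiv:1704.04203 (2017).
\bibitem{Gr} D. Griffeath. \emph{Additive and Cancellative Interacting Particle Systems.} Lecture Notes in Math. 724, Springer, 1979.
\bibitem{Ha} S.J. Handjani. The complete convergence theorem for coexistent threshold voter models. \emph{Ann. Probab.} 27 (1999), 226--245.
\bibitem{NP} C. Neuhauser and S.W. Pacala. An explicitly spatial version of the Lotka--Volterra model with interspecific competition. \emph{Ann. Appl. Probab.} 9 (1999), 1226--1259.
\bibitem{SS} A. Sturm and J.M. Swart. Voter models with heterozygosity selection. \emph{Ann. Appl. Probab.} 18 (2008), 59--99.
\bibitem{Su} A. Sudbury. The branching annihilating process: an interacting particle system. \emph{Ann. Probab.} 18 (1990), 581--601.
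\bibitem{SL} A. Sudbury and P. Lloyd. Quantum operators in classical probability theory IV: quasi-duality and thinnings of interacting particle systems. \emph{Ann. Probab.} 25 (1997), 96--114.
\bibitem{Sw} J.M. Swart. Noninvadability implies noncoexistence for a class of cancellative systems. \emph{Electron. Commun. Probab.} 18 (2013), no. 38.
\end{thebibliography}

\end{document}
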